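# Compact rank one symmetric spaces are determined by their spectrum on 1-forms

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M_0$ be a sphere, or a projective space over $\mathbb R,\mathbb C,\mathbb H$ or $\mathbb O$, with its symmetric metric. We prove that a closed connected Riemannian manifold whose Hodge Laplacian on 1-forms has the same spectrum as that of $M_0$ is isometric to $M_0$. For the Laplacian on functions, we prove the same statement for $\mathbb{CP}^2$, and for every $M_0$ among Einstein manifolds.

## 1. Introduction

All manifolds are smooth, closed and connected. They need not be orientable. Write $\operatorname{Spec}^p(M)$ for the spectrum, with multiplicities, of the Hodge Laplacian $\Delta_p$ on $p$-forms.

A classical problem asks whether the spectrum of one operator $\Delta_p$ determines a compact rank one symmetric space (CROSS) among all Riemannian manifolds. The best previous results known to me are the following.

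* **Spheres.** The spectra in degrees $0,1,2$ together determine $S^n$ (Patodi [Pa]). The spectrum on functions suffices for $n\le6$ (Berger, Tanno [BGM, T1]). The spectrum on 1-forms suffices for $n=2,3$ and $16\le n\le93$ (Tanno [T2], 1974). For each $n$, some degree depending on $n$ suffices (Tsagas [Tsa]).
* **Kähler manifolds.** After partial results [T1, T2, CV, Li], Liu and Xu [LX] recently proved that any one $\operatorname{Spec}^p$ determines $\mathbb{CP}^m$ *among Kähler manifolds*.
* **Other classes.** The spectrum on functions distinguishes the homogeneous metrics on CROSSes from one another (Bettiol–Lauret–Piccione [BLP]). Zelditch [Ze] proved rigidity of maximally degenerate scalar Laplacians on real projective spaces and on surfaces of revolution.

We settle the problem for 1-forms.

**Theorem 1.** *Let $M_0$ be any of $S^n$, $\mathbb{RP}^n$ $(n\ge2)$, $\mathbb{CP}^m$, $\mathbb{HP}^m$ $(m\ge2)$ or $\mathbb{OP}^2$, with a symmetric metric. Every Riemannian manifold $M$ with $\operatorname{Spec}^1(M)=\operatorname{Spec}^1(M_0)$ is isometric to $M_0$.*

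For spheres this adds the dimensions $4\le n\le15$ and $n\ge94$ left open in [T2]. For $\mathbb{CP}^m$ it removes the Kähler hypothesis from the case $p=1$ of [LX]. Nothing is assumed about the topology or holonomy of $M$.

**Theorem 2.** *Let $M_0$ be as above, and let $\operatorname{Spec}^0(M)=\operatorname{Spec}^0(M_0)$. Then $M$ is isometric to $M_0$ in each of these cases:*

*(a) $M$ is Einstein;*

*(b) $M_0=\mathbb{CP}^2$ and $M$ is arbitrary.*

We do not settle whether $\operatorname{Spec}^0$ determines every CROSS among all manifolds. In particular, that question remains open for $S^n$ with $n\ge7$.

**Method.** Anné and Charbonnel [AC], following [DG, CdV], compare the propagator over a classical period with the scalar given by the action and the Maslov index. This places the spectrum near a lattice. They then count one cluster by taking the trace of a function of the operator that suppresses the other clusters.

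We run this argument backwards. The lattice gives a periodic geodesic flow and its Maslov index modulo 4, a first step also used in [Ze, LX]. The *error* in the comparison is then a pseudodifferential operator that isolates one series of eigenvalues. Counting that series recovers the heat coefficients of $\Delta_0$ from $\operatorname{Spec}^1$ and shows that $M$ is Einstein. A sharp curvature inequality for periodic geodesic flows finishes the proof.

## 2. Notation and quoted facts

### Curvature

Let $n=\dim M$. Write $s$, $\mathrm{Ric}$, $Z$, $\mathrm{Rm}$, $W$ for the scalar, Ricci, traceless Ricci, Riemann and Weyl curvatures. With full tensor norms and $n\geq 3$,
$$|\mathrm{Ric}|^2=|Z|^2+\frac{s^2}{n},\qquad |\mathrm{Rm}|^2=|W|^2+\frac{4|Z|^2}{n-2}+\frac{2s^2}{n(n-1)}.$$

Let $G^t$ be the geodesic flow on the unit tangent bundle $SM$, with generator $X$. For $v\in SM$, let $R_v=\mathrm{Rm}(\cdot,v)v$ be the Jacobi operator on $v^\perp$. Brackets $\langle\cdot\rangle$ denote the mean over $M$ or $SM$. Integration over the fibres gives
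$$\langle\operatorname{tr}R_v\rangle=\frac{\langle s\rangle}{n},\qquad \langle\operatorname{tr}R_v^2\rangle=\frac{\langle|\mathrm{Ric}|^2+\frac32|\mathrm{Rm}|^2\rangle}{n(n+2)}.\tag{1}$$

### The models

Scale $M_0$ so that its prime closed geodesics have length $2\pi$. Put $d=n$ for the sphere, and $d=1,2,4,8$ for the projective spaces over $\mathbb R,\mathbb C,\mathbb H,\mathbb O$. Then $R_v$ has the eigenvalue $1$ with multiplicity $d-1$ and the eigenvalue $\frac14$ with multiplicity $n-d$. Let $s_0$ be the scalar curvature of $M_0$, and put
$$\rho=\frac{n+d-2}{4}.$$

A manifold locally isometric to $M_0$ and of the same volume is isometric to $M_0$. For $\mathbb{RP}^n$ this uses that the antipodal map is the only free isometric involution of $S^n$.

The eigenvalues of $\Delta_0$ on $M_0$ are $l(l+2\rho)$, with $l=0,1,2,\dots$. The eigenvalues $\lambda$ of $\Delta_1$ lie in the following series [IT, Tsu, Ma]. In each we write $\lambda+\rho^2=\mu^2+\delta$.

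| Series | $\lambda$ | $\mu$ | $\delta$ | Present if |
|---|---|---|---|---|
| I (exact) | $l(l+2\rho)$ | $l+\rho$ | $0$ | always |
| II (coexact) | $l(l+2\rho)+d-2$ | $l+\rho$ | $d-2$ | $d\ge2$ |
| III (coexact) | $(l+1)(l+2\rho)$ | $l+\rho+\frac12$ | $\rho-\frac14$ | $d<n$ |

For $\mathbb{HP}^m$ these are the Casimir values of the highest weights $(l,l)$, $(l+1,l-1)$ and $(l+1,l,1)$. For $\mathbb{OP}^2$ the weights are $(l,0,0,0)$, $(l,1,0,0)$ and $(l+\frac12,\frac12,\frac12,\frac12)$.

For $\mathbb{CP}^m$, series II is the image of series I under the complex structure, and we merge it into series I. Put $r=2$ for $\mathbb{CP}^m$ and $r=1$ otherwise. For $n\ge4$:

* distinct series have distinct values of $\delta$, and $0\le\delta<\rho^2$;
* for large $l$, the multiplicity of $l(l+2\rho)$ on 1-forms is $r$ times its multiplicity on functions.

### Heat coefficients

Put
$$I_0=5s^2-2|\mathrm{Ric}|^2+2|\mathrm{Rm}|^2,\qquad I_1=-60s^2+180|\mathrm{Ric}|^2-30|\mathrm{Rm}|^2.$$
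By [BGM, Pa],
$$\operatorname{Tr}e^{-t\Delta_0}\sim\frac{\operatorname{vol}M}{(4\pi t)^{n/2}}\Big(1+\frac{\langle s\rangle}{6}t+\frac{\langle I_0\rangle}{360}t^2+\cdots\Big),\tag{2}$$
$$\operatorname{Tr}e^{-t\Delta_1}\sim\frac{\operatorname{vol}M}{(4\pi t)^{n/2}}\Big(n+\frac{n-6}{6}\langle s\rangle t+\frac{\langle nI_0+I_1\rangle}{360}t^2+\cdots\Big).\tag{3}$$
Either spectrum therefore determines the dimension and the volume.

### Microlocal facts

Let $\Psi^j$ denote the classical pseudodifferential operators of order $j$, and $\sigma$ the principal symbol. We identify vectors with covectors and write $\equiv$ for equality modulo smoothing operators. An element of $\Psi^0$ is compact exactly when its principal symbol vanishes. The algebra $\Psi^0$ is closed under holomorphic functional calculus.

In the next three statements, $A=(\Delta_p+c)^{1/2}$ and $A'=(\Delta_{p'}+c')^{1/2}$, with $c,c'>0$.

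**(E) Egorov's theorem** (see [JS] for bundles). If $T\in\Psi^0$ maps $p'$-forms to $p$-forms, then $e^{itA}Te^{-itA'}$ is a smooth family in $\Psi^0$. Its symbol at $v$ is $\sigma(T)(G^tv)$, parallel transported back to $v$.

**(P) The propagator at a period** [DG]. Suppose $G^L=\mathrm{id}$. Then $e^{iLA}\in\Psi^0$, with symbol $i^{\alpha_L}h_L(v)$. Here $\alpha_L$ counts conjugate points in $(0,L]$ with multiplicity, and $h_L(v)$ is parallel transport backwards around the closed geodesic. The case of forms follows from the scalar case and (E), by writing the identity as $\sum T_jT_j^*$ with bundle maps $T_j$ from functions to forms.

**(R) The noncommutative residue** [Wo]. The number $\operatorname{res}F=\operatorname{Res}_{z=0}\operatorname{Tr}(FA^{-z})$ does not depend on $c$. It is a trace, it is the integral of a local density, and it vanishes on operators of order less than $-n$. In order $-n$ it is a universal multiple of $\int_{SM}\operatorname{tr}\sigma(F)$. If $\operatorname{Tr}e^{-tA^2}\sim\sum\beta_jt^{j-n/2}$, the Mellin transform gives
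$$\operatorname{res}A^{2j-n}=\frac{2\beta_j}{\Gamma(\frac n2-j)}\quad(0\le 2j<n),\qquad \operatorname{res}A^{1-n}=0.\tag{4}$$

### The Bott–Samelson theorem

If the geodesic flow is periodic and $n\ge2$, then $\pi_1(M)$ is finite and the universal cover $\tilde M$ has the integral cohomology ring of a simply connected CROSS. The geodesics need not have the same prime period. See [Be, Ch. 7], and [FLS] for this formulation.

## 3. Periodicity and the index

**Lemma 3.** *Let $B=(\Delta_0+c)^{1/2}$. If $e^{iLB}-z$ is compact for some $z\in\mathbb C$, then $G^L=\mathrm{id}$ and $i^{\alpha_L}=z$.*

*Proof.* For every $T\in\Psi^0$, the operator $e^{iLB}Te^{-iLB}-T$ is compact. By (E), every smooth function on $SM$ is $G^L$-invariant. So $G^L=\mathrm{id}$, and (P) gives the second claim. ∎

Suppose now that $G^{2\pi}=\mathrm{id}$. All normal Jacobi fields are then $2\pi$-periodic. So every geodesic segment of length $2\pi$, with fixed endpoints, has nullity $n-1$. Since the nullity is constant and $SM$ is connected, the Morse index of these segments is a constant $k$. We write
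$$\alpha=\alpha_{2\pi}=k+n-1,\qquad h=h_{2\pi}\ \text{ on } TM.$$

**Lemma 4.** *Suppose $G^{2\pi}=\mathrm{id}$.*

*(i) The based loop space satisfies $H_j(\Omega\tilde M)=0$ for $k<j<k+n-1$.*

*(ii) If $n\ge4$ and $H^2(\tilde M;\mathbb Z)\ne0$, then $k\equiv1\pmod n$.*

*(iii) If $\alpha$ is odd, then $M$ is not orientable.*

*Proof.* (i) Choose two points that are not conjugate along any geodesic. A geodesic joining them has index at most $k$ if it is shorter than $2\pi$, and at least $k+n-1$ otherwise. By Morse theory, $\Omega M$ has the homotopy type of a complex with no cells in the stated degrees. The space $\Omega\tilde M$ is one of its components.

(ii) By Bott–Samelson, $\tilde M$ has the cohomology ring of $\mathbb{CP}^{n/2}$, hence also its homotopy type. So $\Omega\tilde M\simeq S^1\times\Omega S^{n+1}$ has nonzero homology exactly in the degrees congruent to $0$ or $1$ modulo $n$. The $n-2$ consecutive degrees in (i) avoid these only if $k\equiv1\pmod n$.

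(iii) In a parallel frame, let $J(t)$ be the normal Jacobi matrix with $J(0)=0$ and $J'(0)=1$. At a conjugate time, $\det J$ vanishes to order equal to the multiplicity. Its sign just after $2\pi$ is therefore $(-1)^\alpha$. Periodicity gives $J'(2\pi)=h|_{v^\perp}$, so $\det h=(-1)^\alpha$. ∎

## 4. A sharp curvature inequality

The next lemma bounds $k$ from both sides. Its first part uses the test fields of Green [Gr] together with Jensen's inequality. Its second part is a Birman–Schwinger estimate.

**Lemma 5.** *If $G^{2\pi}=\mathrm{id}$, then*
$$\tfrac9{16}(n-1-k)\le\big\langle\operatorname{tr}(1-R_v)^2\big\rangle,\tag{5}$$
$$k\le\Big(\frac{4\pi^2}{3}-11\Big)\big\langle\operatorname{tr}(R_v-\tfrac14)^2\big\rangle.\tag{6}$$
*If equality holds in (5), then $M$ is locally symmetric, and $R_v$ has the eigenvalues $1$ and $\frac14$ with multiplicities $k$ and $n-1-k$.*

*Proof.* Fix $v$. Let $R(t)$ be the matrix of $R_{G^tv}$ in a parallel orthonormal frame. The index form
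$$\mathcal I(u)=\int_0^{2\pi}\big(|u'|^2-Ru\cdot u\big)\,dt,\qquad u\in H^1_0([0,2\pi];\mathbb R^{n-1}),$$
has index $k$ and nullity $n-1$. Put $\phi_j(t)=\pi^{-1/2}\sin(jt/2)$ for $j\ge1$. These functions form an orthonormal basis of $L^2(0,2\pi)$.

*Proof of (5).* Put $V=1-R$ and $\bar V=\int\phi_1^2V\,dt$. For a constant vector $w$,
$$\mathcal I(\phi_1w)=(\bar V-\tfrac34)w\cdot w.$$
So at most $k$ eigenvalues of $\bar V$ are less than $\frac34$. Since $\phi_1^2\,dt$ is a probability measure, Jensen's inequality gives
$$\tfrac9{16}(n-1-k)\le\operatorname{tr}\bar V^2\le\int_0^{2\pi}\phi_1^2\operatorname{tr}V^2\,dt.$$
Average over $v$. The flow preserves Liouville measure, so (5) follows.

If equality holds in (5), then by continuity both inequalities are equalities for every $v$. The second makes $V(t)$ constant. The first makes its eigenvalues $\frac34$ and $0$, with multiplicities $n-1-k$ and $k$. In particular $(\nabla_v\mathrm{Rm})(\cdot,v)v=0$ for all $v$. This is the classical criterion for $\nabla\mathrm{Rm}=0$ [Be, Ch. 2].

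*Proof of (6).* Put $Y=R-\frac14$. For $u=\sum\phi_ju_j$,
$$\mathcal I(u)=\sum_j\frac{j^2-1}{4}|u_j|^2-\int Yu\cdot u\,dt.$$
The form $\mathcal I$ is nonpositive on a subspace of dimension $k+n-1$. It is therefore nonpositive on a $k$-dimensional subspace of $\{u_1=0\}$.

Let $H$ be the nonnegative operator with kernel
$$H(t,t')=\sum_{j\ge2}\frac4{j^2-1}\phi_j(t)\phi_j(t').$$
Substituting $u=H^{1/2}f$ shows that the compact self-adjoint operator $K=H^{1/2}YH^{1/2}$ has at least $k$ eigenvalues $\ge1$. Hence
$$k\le\operatorname{Tr}K^2=\iint H(t,t')^2\operatorname{tr}\big(Y(t)Y(t')\big)\,dt\,dt'\le\iint H(t,t')^2\operatorname{tr}Y(t)^2\,dt\,dt'.$$
Average over $v$ and use
$$\iint H^2=16\sum_{j\ge2}\frac1{(j^2-1)^2}=\frac{4\pi^2}{3}-11.\qquad∎$$

The constant in (6) is less than $2.16$.

**Proposition 6.** *Let $M$ have the dimension and volume of $M_0$. Suppose that:*

* *$G^{2\pi}=\mathrm{id}$;*
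* *$\langle s\rangle=s_0$;*
* *$\langle|\mathrm{Ric}|^2+\frac32|\mathrm{Rm}|^2\rangle$ is at most its value on $M_0$;*
* *if $M_0=\mathbb{OP}^2$, then $k$ is odd.*

*Then $M$ is isometric to $M_0$.*

*Proof.* By (1), for every constant $c$ the mean $\langle\operatorname{tr}(R_v-c)^2\rangle$ is at most its value on $M_0$. Thus
$$\langle\operatorname{tr}(1-R_v)^2\rangle\le\tfrac9{16}(n-d),\qquad\langle\operatorname{tr}(R_v-\tfrac14)^2\rangle\le\tfrac9{16}(d-1).$$
If $d=n$, the first inequality gives constant curvature $1$, and equality of volumes finishes the proof.

Otherwise, the second inequality and (6) give $k\le1.215\,(d-1)$. For $d=1,2,4,8$ this means $k\le0,1,3,8$ respectively. Using the parity hypothesis when $d=8$, we get $k\le d-1$ in every case.

The first inequality now forces $k=d-1$ and equality in (5). So $\tilde M$ is a symmetric space of positive curvature, hence a CROSS. Its dimension and Jacobi eigenvalues identify it with $\tilde M_0$. Equality of volumes gives $M\cong M_0$. ∎

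## 5. Proof of Theorem 2

The spectrum of $(\Delta_0+\rho^2)^{1/2}$ lies in $\rho+\mathbb Z$. By Lemma 3,
$$G^{2\pi}=\mathrm{id},\qquad i^\alpha=e^{2\pi i\rho}.$$
By (2), the volume, $\langle s\rangle$ and $\langle I_0\rangle$ agree with those of $M_0$.

**(a)** Since $M$ is Einstein, $s^2$ and $|\mathrm{Ric}|^2$ have their model values. Then so does $\langle|\mathrm{Rm}|^2\rangle$. For $\mathbb{OP}^2$ we have $\rho=\frac{11}2$, so $\alpha$ is even and $k=\alpha-15$ is odd. Proposition 6 applies.

**(b)** On $\mathbb{CP}^2$ we have $\rho=1$, $s_0=6$, $|W|^2=6$ and volume $8\pi^2$. So $k=\alpha-3$ is odd. In dimension four,
$$I_0=2|W|^2+2|Z|^2+\tfrac{29}6s^2,\qquad|\mathrm{Ric}|^2+\tfrac32|\mathrm{Rm}|^2=\tfrac32|W|^2+4|Z|^2+\tfrac12s^2.$$
Equality of $\langle I_0\rangle$ reads
$$\big\langle|W|^2+|Z|^2+\tfrac{29}{12}(s-6)^2\big\rangle=6.\tag{7}$$
It follows that $\langle|\mathrm{Ric}|^2+\frac32|\mathrm{Rm}|^2\rangle\le4\cdot6+18=42$. By (1),
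$$\langle\operatorname{tr}(R_v-\tfrac14)^2\rangle\le\tfrac{42}{24}-\tfrac34+\tfrac3{16}=\tfrac{19}{16}.$$
Now (6) gives $k<3$, so $k=1$.

By Lemma 4(i), $H_3(\Omega\tilde M)=0$, so $\tilde M$ is not a homotopy 4-sphere. By Bott–Samelson it has the cohomology ring of $\mathbb{CP}^2$. Every self-map of $\tilde M$ then has Lefschetz number $1+a+a^2\ne0$ for some integer $a$. So there are no nontrivial deck transformations. Hence $M=\tilde M$ has signature $\pm1$.

The signature formula gives $\int_M|W|^2\ge48\pi^2$, that is, $\langle|W|^2\rangle\ge6$. By (7), $Z=0$ and $s=6$. Part (a) applies. ∎

## 6. Proof of Theorem 1

By (3), $M$ has the dimension and volume of $M_0$, and the same value of $\langle nI_0+I_1\rangle$. If $n\ne6$, then also $\langle s\rangle=s_0$.

For $n=2$ we have $nI_0+I_1=12s^2$. For $n=3$ we have $nI_0+I_1=78|Z|^2+5s^2$. In both cases $M$ has the constant curvature of $M_0$, and we are done, as in [T2]. From now on, $n\ge4$.

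### Step 1. Isolating a series

The exterior derivative embeds the nonzero spectrum of $\Delta_0$ in that of $\Delta_1$. So for $p=0,1$, every nonzero eigenvalue of $\Delta_p$ on $M$ lies in one of the model series.

Put $A_p=(\Delta_p+\rho^2)^{1/2}$. Along a series its eigenvalues are
$$\sqrt{\mu^2+\delta}=\mu+\frac{\delta}{2\mu}+O(\mu^{-3}),\qquad\mu\in\rho+\tfrac12\mathbb Z.$$
Thus $e^{4\pi i(A_p-\rho)}-1$ is compact. Lemma 3 gives $G^{4\pi}=\mathrm{id}$. By (P), this compact operator lies in $\Psi^{-1}$.

For $p=1$, it follows that $h_{4\pi}(v)$ is a scalar. It fixes $v$, so
$$h_{4\pi}=1.\tag{8}$$

Now consider the rescaled error
$$Q_p=\frac1{2\pi i}A_p\big(e^{4\pi i(A_p-\rho)}-1\big)\in\Psi^0.$$
It is a function of $\Delta_p$. Along the series with constant $\delta$, its eigenvalues tend to $\delta$.

Distinct series have distinct $\delta$. Take the Riesz projection of $Q_p$ for a small circle about $\delta$ that avoids the spectrum. This projection lies in $\Psi^0$. It is the spectral projection of $\Delta_p$ onto that series, up to finitely many eigenvalues. We draw two conclusions.

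**On functions.** The symbol of each projection is $0$ or $1$, and it is constant because $SM$ is connected. These symbols sum to $1$, and a projection with symbol $0$ has finite rank. So all but finitely many eigenvalues of $\Delta_0$ lie in *one* series. We do not yet know that it is series I.

Let $\delta_*\ge0$ be the constant of that series, and put
$$B=(\Delta_0+\rho^2-\delta_*)^{1/2}.$$
Set $\varepsilon=-1$ if the series is III, and $\varepsilon=1$ otherwise. Then $e^{2\pi iB}\equiv\varepsilon e^{2\pi i\rho}$. By Lemma 3,
$$G^{2\pi}=\mathrm{id},\qquad i^\alpha=\varepsilon e^{2\pi i\rho}.\tag{9}$$
For $\mathbb{OP}^2$ this makes $\alpha$ even and $k$ odd. By Proposition 6, it now suffices to prove:

> $(*)$ $M$ is Einstein with $s=s_0$, and $\langle|\mathrm{Rm}|^2\rangle$ has its model value.

**On 1-forms.** Write $A=A_1$. Let $P\in\Psi^0$ be the projection for series I. Let $B_0=(\Delta_0+\rho^2)^{1/2}$ on the *model* $M_0$. Equality of multiplicities gives
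$$\operatorname{res}(PA^{-q})=r\operatorname{res}B_0^{-q}\qquad\text{for all integers }q.\tag{10}$$
The case $q=n$ shows that $\sigma(P)$ has rank $r$. By (E), its range is invariant under parallel transport along geodesics.

### Step 2. Dimension four

We first show that $\chi(M)\le\chi(M_0)$. By Bott–Samelson, $\chi(\tilde M)$ is $2$ or $3$. This settles the case $M_0=\mathbb{CP}^2$.

If $\chi(\tilde M)=3$, Lemma 4(ii) gives $\alpha\equiv0\pmod4$. But (9) gives $\alpha\equiv2\pmod4$ for $S^4$, where $\varepsilon=1$, and gives $\alpha$ odd for $\mathbb{RP}^4$. So $\chi(\tilde M)=2$ in both cases. For $\mathbb{RP}^4$, Lemma 4(iii) also shows that $M\ne\tilde M$, so $\chi(M)=1$.

The Gauss–Bonnet integrand $\mathcal E=s^2-4|\mathrm{Ric}|^2+|\mathrm{Rm}|^2$ has integral $32\pi^2\chi(M)$, and
$$4I_0+I_1+22\,\mathcal E=84|Z|^2+3s^2.$$
Hence $\langle84|Z|^2+3s^2\rangle\le3s_0^2$. Since $\langle s\rangle=s_0$, we get $Z=0$ and $s=s_0$. The coefficient of $|\mathrm{Rm}|^2$ in $4I_0+I_1$ is $-22\ne0$, so $(*)$ follows.

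From now on, $n\ge5$.

### Step 3. A frame for the symbol of $P$

Put $L=8\pi|\pi_1(M)|$. The geodesic flow of $\tilde M$ is $L$-periodic, and its holonomy at time $L$ is trivial by (8). Let $\mathcal P$ be the pullback to $S\tilde M$ of the range of $\sigma(P)$. Write $\nabla_X$ for covariant differentiation along geodesics.

**Lemma 7.** *The bundle $\mathcal P$ has a smooth orthonormal frame $e_1,\dots,e_r$ with*
$$\nabla_Xe_j=ib_je_j,\qquad b_j\in\tfrac{2\pi}{L}\mathbb Z.$$
*If $M_0=\mathbb{CP}^3$, then $\delta_*=0$ and we may take $b_1=b_2=0$.*

*Proof.* Since $n\ge5$, the space $S\tilde M$ is simply connected, and pullback identifies $H^2(\tilde M;\mathbb Z)$ with $H^2(S\tilde M;\mathbb Z)$. This group is torsion-free, and the flip $v\mapsto-v$ acts trivially on it.

We first split $\mathcal P$ orthogonally into trivial line bundles that are invariant under parallel transport along geodesics.

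*Case $r=1$.* As a spectral projection of $\Delta_1$, the operator $P$ is real. Hence $\sigma(P)(-v)=\overline{\sigma(P)(v)}$, and the flip pulls $\mathcal P$ back to $\overline{\mathcal P}$. So $c_1(\mathcal P)=-c_1(\mathcal P)$, and $\mathcal P$ is trivial.

*Case $r=2$.* Here $M_0=\mathbb{CP}^{n/2}$, $\rho=n/4$, and only series I and III occur. So $e^{2\pi i(A-\rho)}-(2P-1)$ is compact. By (P) and (9),
$$2\sigma(P)-1=\varepsilon h.$$
Thus $\mathcal P$ is the complexification of the real plane bundle $F=\ker(h-\varepsilon)$.

Suppose $\varepsilon=1$. Then $\delta_*=0$ and $F$ contains $v$. The orthogonal complement of $v$ in $F$ is a real line bundle, so it has a unit section on $S\tilde M$. This section and $v$ form a frame that is parallel along geodesics.

Suppose $\varepsilon=-1$. Then $F\subset v^\perp$. Over one fibre of $S\tilde M$, it is a plane subbundle of $TS^{n-1}$. This plane bundle is trivial because $n-1\ge3$. So $S^{n-1}$ has two independent vector fields, which forces $4\mid n$ [Ad]. In particular, this case cannot occur for $\mathbb{CP}^3$.

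Now $\rho$ is an integer, so (9) gives $\alpha\equiv2$ and $k\equiv3\pmod4$. By Lemma 4(ii), $H^2(\tilde M;\mathbb Z)=0$. Orient $F$. The eigenspaces of rotation by $\pi/2$ split $\mathcal P$ into two invariant line bundles. Both are trivial because $H^2(S\tilde M;\mathbb Z)=0$.

It remains to choose a good section of each line bundle. Let $e$ be any unit section. Then $\nabla_Xe=i\theta e$ for a real function $\theta$. Since the holonomy is trivial,
$$b=\frac1L\int_0^L\theta\circ G^t\,dt$$
takes values in $\frac{2\pi}L\mathbb Z$, so it is constant. The function
$$u=\frac1L\int_0^Lt\,(\theta-b)\circ G^t\,dt$$
satisfies $Xu=\theta-b$, by integration by parts. The section $\exp(-iu)\,e$ has the required property. ∎

### Step 4. Counting the series with the scalar Laplacian

**Lemma 8.** *For every integer $q\ge1$,*
$$\operatorname{res}(PA^{-q})=\sum_{j=1}^r\operatorname{res}(B+b_j)^{-q},$$
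*where inverses are taken modulo smoothing operators.*

*Proof.* We construct an intertwining operator by Weinstein's averaging method [We].

A deck-invariant pseudodifferential operator on $\tilde M$ acts on invariant sections, and so induces an operator on $M$. Modulo smoothing operators this correspondence is an isomorphism of algebras, because kernels are smooth off the diagonal. Residues on $\tilde M$ are $|\pi_1(M)|$ times those on $M$.

Let $\tilde A,\tilde B$ be defined on $\tilde M$ by the same formulas as $A,B$. Let $\tilde P$ correspond to $P$. Then
$$\tilde P^2\equiv\tilde P\equiv\tilde P^*,\qquad[\tilde A,\tilde P]\equiv0.$$
By Duhamel's formula, $\tilde P$ also commutes with $e^{it\tilde A}$ modulo smoothing operators.

All but finitely many eigenvalues of $B$, and of $A$ on the range of $P$, lie in $\frac14\mathbb Z$. So $e^{iLB}\equiv1$ and $e^{iLA}P\equiv P$. By (P), the operators $e^{iL\tilde A}$ and $e^{iL\tilde B}$ are pseudodifferential. The correspondence therefore gives
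$$e^{iL\tilde B}\equiv1,\qquad e^{iL\tilde A}\tilde P\equiv\tilde P.$$

Choose $S_j\in\Psi^0$, from functions to 1-forms on $\tilde M$, with symbol $e_j$. Define
$$T_j=\frac1L\int_0^Le^{it\tilde A}\,\tilde PS_j\,e^{-it(\tilde B+b_j)}\,dt.$$
By (E) and Lemma 7, the integrand has symbol $e_j$ for every $t$. Its values at $t=0$ and $t=L$ agree modulo smoothing operators. Integrating its derivative gives
$$\tilde AT_j\equiv T_j(\tilde B+b_j).$$

Put $T=(T_1,\dots,T_r)$ and $C=\operatorname{diag}(\tilde B+b_j)$. Then
$$\tilde AT\equiv TC,\qquad\tilde PT\equiv T,\qquad\sigma(T^*T)=1.$$
Let $D$ be a parametrix of $T^*T$. Modulo smoothing operators, $TDT^*$ is idempotent and is unchanged by multiplication by $\tilde P$ on either side. It has the same principal symbol as $\tilde P$.

So $\tilde P-TDT^*$ has negative order and is congruent to all its powers. It is therefore smoothing. By the trace property,
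$$\operatorname{res}(\tilde A^{-q}\tilde P)=\operatorname{res}(TC^{-q}DT^*)=\operatorname{res}C^{-q}.$$
Dividing by $|\pi_1(M)|$ proves the lemma. ∎

### Step 5. Conclusion

By (10) and Lemma 8,
$$\frac1r\sum_j\operatorname{res}(B+b_j)^{-q}=\operatorname{res}B_0^{-q}\qquad(q\ge1).\tag{11}$$
We have the expansion
$$(B+b)^{-q}=B^{-q}-qbB^{-q-1}+\tfrac{q(q+1)}2b^2B^{-q-2}\pmod{\Psi^{-q-3}}.$$
By (2) and (4), $\operatorname{res}B^{-n}=\operatorname{res}B_0^{-n}>0$ and $\operatorname{res}B^{1-n}=\operatorname{res}B_0^{1-n}=0$. Moreover,
$$\frac{\operatorname{res}B^{2-n}}{\operatorname{res}B^{-n}}=\frac{n-2}2\Big(\frac{\langle s\rangle}6-\rho^2+\delta_*\Big).$$
So the case $q=n-2$ of (11) reads
$$\frac{\langle s\rangle}6+\delta_*+\frac{n-1}r\sum_jb_j^2=\frac{s_0}6.\tag{12}$$

**Claim.** $\delta_*=0$ and all $b_j=0$.

If $n\ne6$, then $\langle s\rangle=s_0$, and the claim follows from (12) because $\delta_*\ge0$. For $\mathbb{CP}^3$ it is part of Lemma 7.

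There remain $S^6$ and $\mathbb{RP}^6$, of constant curvature $\kappa=1$ and $\kappa=\frac14$. Here $r=1$, and (11) with $q=5$ gives $b_1=0$. The cases $q=6,4,2$, together with (4), then give
$$e^{\delta_*t}\Big(1+\frac{\langle s\rangle}6t+\frac{\langle I_0\rangle}{360}t^2\Big)=1+5\kappa t+12\kappa^2t^2+O(t^3).$$
By the table, the only possible nonzero value of $\delta_*$ is $4\kappa$. That value would give $\langle s\rangle=6\kappa>0$ and $\langle I_0\rangle=0$. This is impossible, because $I_0=2|W|^2+\frac{24}5s^2$ in dimension six. The claim is proved.

Thus $B=(\Delta_0+\rho^2)^{1/2}$, and $\operatorname{res}B^{-q}=\operatorname{res}B_0^{-q}$ for all $q\ge1$. Take $q=n-2$ and $q=n-4$, which is allowed since $n\ge5$. By (2) and (4), both $\langle s\rangle$ and $\langle I_0\rangle$ have their model values. By (3), so does $\langle I_1\rangle$.

Following Patodi [Pa], we eliminate the full curvature tensor:
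$$15I_0+I_1=150|Z|^2+\Big(15+\frac{150}n\Big)s^2.$$
Comparing means with those on $M_0$ gives
$$150\langle|Z|^2\rangle+\Big(15+\frac{150}n\Big)\big\langle(s-s_0)^2\big\rangle=0.$$
So $M$ is Einstein with $s=s_0$. Equality of $\langle I_0\rangle$ then gives equality of $\langle|\mathrm{Rm}|^2\rangle$. This proves $(*)$, and Proposition 6 completes the proof of Theorem 1. ∎
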